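\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem{corollarya}{Corollary}
\renewcommand{\thecorollarya}{\Alph{corollarya}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\theoremstyle{remark}
\newtheorem{notation}[lem]{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
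\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\mathsf{d}}

\begin{document}
\title{From transverse slices to affine Springer fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 1988, Kazhdan and Lusztig attached an affine Springer fibre to every regular semisimple element $\gamma$ of a loop Lie algebra. When $\gamma$ is topologically nilpotent its eigenvalues trace out a positive braid, and the constructions of Steinberg, He-Lusztig and Malten turn that braid into a slice transverse to conjugacy classes. Nonabelian Hodge theory suggests that, up to a lattice, the affine Springer fibre has the homotopy type of the unipotent locus of this slice. The moduli spaces that would explain this have only been available for homogeneous $\gamma$.

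We prove this homotopy equivalence for every complex reductive group and every such $\gamma$, compatibly with reduction types and Springer actions. It follows that the homotopy type of an affine Springer fibre depends only on its root valuation stratum. It also follows that for every algebraic knot the lowest row of Khovanov-Rozansky homology is the cohomology of the compactified Jacobian, as predicted by Oblomkov-Rasmussen-Shende, once the filtrations are forgotten.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1988, Kazhdan and Lusztig carried Springer's fixed point varieties over to loop groups \cite{KL}. Fix a connected reductive group $G$ over $\C$, with Borel subgroup $B=TN_+$, opposite unipotent radical $N_-$, root system $\fR$ and Weyl group $W$. For an element $\gamma$ of $\g[[t]]$ which is regular semisimple over $\C((t))$, they show that the \emph{affine Springer fibre}
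\[
\Gr_\gamma:=\{g\in G((t)):g^{-1}\gamma g\in\g[[t]]\}/G[[t]]
\]
is a locally finite union of projective varieties, on which a lattice $\Lambda$ in the centraliser of $\gamma$ acts freely with compact quotient. We give it the classical topology. In type $\mathsf A$ these quotients are essentially the compactified Jacobians of plane curve singularities \cite{La}.

Throughout, we assume that $\gamma$ is \emph{topologically nilpotent}, meaning that $\gamma(0)$ is nilpotent. We also assume that $\gamma$ converges, which is harmless because affine Springer fibres are locally constant in $\gamma$ \cite[\S3.5]{Ng}. Then $\gamma$ is conjugate to a Puiseux series $\lambda$ with values in $\ft$. As $t$ runs around a small circle, $-\re\lambda$ crosses a sequence of walls, and these spell out a positive braid $\beta$, the \emph{braid of $\gamma$} (Definition \ref{def:braid}). We denote its image in $W$ by $w$; then $\Lambda=X_*(T)^w$.

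\begin{defn}
Let $p_i:\C\to N_+$ parametrise the simple root subgroups and let $\dot s_i$ be Tits' lifts of the simple reflections. The \emph{slice} of $\beta=b_{i_1}\cdots b_{i_\ell}$ is $S_\beta:=\C^\ell\times(T^w)^\circ$, together with the map
\[
\mu:S_\beta\longrightarrow G,\qquad(z,h)\longmapsto p_{i_1}(z_1)\dot s_{i_1}\cdots p_{i_\ell}(z_\ell)\dot s_{i_\ell}\,h .
\]
Writing $h=\exp(-2\pi i\kappa)$ gives its universal cover $\tilde S_\beta:=\C^\ell\times\ft^w$, whose deck group is $\Lambda$.
\end{defn}

\begin{example}
Let $G=\mathrm{SL}_2$ and let $\gamma$ have eigenvalues $\pm t^{3/2}$. Then $\Gr_\gamma$ is a projective line and $\beta=b_1^3$. The locus where $\mu$ is unipotent is the nodal cubic surface
\[
z_1z_2z_3-z_1-z_2-z_3=2,
\]
which has the homotopy type of a $2$-sphere. It is affine, so no algebraic map from $\Gr_\gamma$ accounts for this.
\end{example}

Evidence for a relationship between $\Gr_\gamma$ and $S_\beta$ has come from two directions.

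The first is the theory of conjugacy classes. For a Coxeter element $S_\beta$ is Steinberg's cross section \cite{St}. Its generalisations are due to Sevostyanov \cite{Se} and He-Lusztig \cite{HL}; Malten \cite{Ma} unified them through a criterion on roots and braids, and Nie-Tan-Yu \cite{NTY} gave a short proof under a convexity hypothesis. Lusztig's map from classes in $W$ to unipotent classes \cite{Lu} records the smallest class meeting such a slice. Yun \cite{Yu} recovered this map from the \emph{reduction types} of $\gamma$, which are the nilpotent orbits of the elements $(g^{-1}\gamma g)(0)$ for $g$ in $\Gr_\gamma$. Duan \cite{Du} matched the dimensions of the slices with those of the corresponding affine Springer fibres.

The second is knot theory. Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that the Khovanov-Rozansky homology of an algebraic knot is computed by the Hilbert schemes of its singularity; its lowest row should then be the cohomology of the compactified Jacobian with its perverse filtration. Maulik \cite{Mau} proved the equality of Euler characteristics, and further cases are known by computing both sides, see e.g.\ \cite{Me,KT}. Shende-Treumann-Zaslow \cite{STZ} proposed nonabelian Hodge theory as the explanation. Trinh \cite{Tr} showed that this knot homology is encoded in the Springer theory of the variety
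\[
\cZ(\beta):=\bigl\{(u,B',B_0,\dots,B_\ell):u\in[B',B'],\ B_{j-1}\xrightarrow{s_{i_j}}B_j,\ B_\ell=uB_0u^{-1}\bigr\},
\]
where $B'$ and the $B_j$ are Borel subgroups and the arrows denote relative position, and proposed comparing $[\cZ(\beta)/G]$ with affine Springer fibres for all $G$.

When $\gamma$ is \emph{homogeneous}, meaning that $\lambda$ is a single power of $t$, Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY} constructed a space of irregular connections with the cohomology of the affine Springer fibre, together with a map to the braid side which they conjectured to be an analytic isomorphism. In general there is no $\C^\times$-action, and the Stokes data of an irregular connection involve the wrong braid: near a pole the largest exponent of $\lambda$ dominates, whereas for $\beta$ it is the smallest. To our knowledge, no comparison map has been constructed in the inhomogeneous case.

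\begin{defn}
Let $\cN$ be the nilpotent cone of $\g$, mapped onto the unipotent variety by $X\mapsto\exp(-2\pi iX)$. A \emph{test variety} is a variety $Y$ with a $G\times\C^\times$-equivariant projective morphism $Y\to\cN$. We set
\[
\Gr_\gamma(Y):=\{(g,y):g^{-1}\gamma g\in\g[[t]],\ y\mapsto(g^{-1}\gamma g)(0)\}/G[[t]],\qquad S_\beta(Y):=S_\beta\times_GY,
\]
and define $\tilde S_\beta(Y)$ likewise.
\end{defn}

Thus $\Gr_\gamma(\cN)=\Gr_\gamma$, and $S_\beta(\cN)$ is the unipotent locus of the slice. The Springer resolution $\tilde\cN$ yields the affine Springer fibre $\Fl_\gamma=\Gr_\gamma(\tilde\cN)$ in the affine flag variety.

\begin{notation}
The group $\tilde T:=\{d\in T:w(d)d^{-1}\in(T^w)^\circ\}$ acts on $S_\beta$ by conjugation. Its maximal compact subgroup has an extension $\Theta$ by $\Lambda$ which acts on $\tilde S_\beta$ and embeds in the centraliser of $\gamma$; see \eqref{eq:theta}.
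\end{notation}

The algebraic input is the following

\begin{prop*}
Let $\beta$ be the braid of $\gamma$.
\begin{enumerate}[\normalfont(i)]
\item The map $G\times S_\beta\to G$ sending $(g,s)$ to $g\mu(s)g^{-1}$ is smooth.
\item There is an isomorphism $\cZ(\beta)\simeq G\times^{\tilde T}S_\beta(\tilde\cN)$, and this variety is irreducible.
\end{enumerate}
\end{prop*}

Our main result is

\begin{thm*}
Let $G$ be a connected reductive group over $\C$, and let $\gamma$ be regular semisimple and topologically nilpotent, with braid $\beta$. There is a continuous $\Theta$-equivariant map $\Psi:\Gr_\gamma\to\tilde S_\beta(\cN)$ with the following properties.
\begin{enumerate}[\normalfont(i)]
\item For every test variety $Y$ it lifts, naturally in $Y$, to a $\Theta$-equivariant map
\[
\Psi:\Gr_\gamma(Y)\longrightarrow\tilde S_\beta(Y)
\]
which identifies $\Gr_\gamma(Y)$ with the pullback of $\tilde S_\beta(Y)$.
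\item Each of these maps is a homotopy equivalence.
\item In particular there is an equivalence of homotopy quotients $[\Fl_\gamma/\Theta]\simeq[\cZ(\beta)/G]$, which respects the Springer actions of $W$ on cohomology.
\end{enumerate}
\end{thm*}

\begin{example}
If $\gamma$ in $\g[[t]]$ is any regular semisimple element, then $t\gamma$ is topologically nilpotent and $\Gr_\gamma=\Gr_{t\gamma}(\{0\})$. Hence $\Gr_\gamma/\Lambda$ is always homotopy equivalent to a smooth affine variety, namely $\mu^{-1}(1)$ for the braid of $t\gamma$.
\end{example}

\begin{example}
The branch $(s^4,s^6+s^7)$ gives an inhomogeneous element for $\mathrm{SL}_4$, with eight roots of valuation $3/2$ and four of valuation $7/4$. Its compactified Jacobian, of dimension $8$, is homotopy equivalent to the subvariety of $\C^{19}$ cut out by the three equations saying that $\mu$ is unipotent.
\end{example}

The proof uses no harmonic metrics and no global curve. In \S\ref{sec:hitchin} we embed $\Gr_\gamma$ in a complex manifold $M$ of Higgs fields on a disc, which has the same dimension as $S_\beta$. In \S\ref{sec:wkb} we turn these Higgs fields into connections with a small parameter $\hbar$. On a closed neighbourhood $U$ of $\Gr_\gamma$, compact modulo $\Lambda$, their Stokes data define maps $\Psi_\hbar:U(Y)\to\tilde S_\beta(Y)$. Write $\bar\Psi_\hbar$ for the composition with the projection to $S_\beta(Y)$, and $\|\cdot\|$ for the size of a point of $S_\beta$ (Notation \ref{not:size}). A degree argument then deduces the main Theorem from the following

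\begin{lem*}
Let $\hbar_j\to0$, and let $m_j\to m$ and $m_j'\to m'$ in $U(Y)$.
\begin{enumerate}[\normalfont(i)]
\item We have $\hbar_j\log\|\bar\Psi_{\hbar_j}(m_j)\|\to0$ if and only if $m$ lies in $\Gr_\gamma(Y)$.
\item If $\bar\Psi_{\hbar_j}(m_j)=\bar\Psi_{\hbar_j}(m'_j)$ for all $j$, then $m$ lies in $\Lambda m'$.
\end{enumerate}
\end{lem*}

We return to the two settings above. Recall that the \emph{root valuation stratum} of $\gamma$ \cite{GKM} is the datum of $w$ and of the valuations of the $\alpha(\lambda)$ for $\alpha$ in $\fR$, up to the action of $W$.

\begin{corollarya}\label{cor:A}
\begin{enumerate}[\normalfont(i)]
\item The homotopy type of $\Gr_\gamma(Y)$ depends only on $Y$ and on the root valuation stratum of $\gamma$.
\item A nilpotent orbit is a reduction type of $\gamma$ if and only if the corresponding unipotent class meets $\mu(S_\beta)$.
\item Every elliptic class of $W$ contains an element $w$ of minimal length whose reduced braid is the braid of some $\gamma$. The unipotent locus of its He-Lusztig slice is then homotopy equivalent to $\Gr_\gamma$, and the unipotent classes meeting $BwB$ correspond exactly to the reduction types of $\gamma$.
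\end{enumerate}
\end{corollarya}

Part (iii) explains without any case analysis why the maps of Lusztig and Yun agree on elliptic classes.

\begin{corollarya}\label{cor:B}
Let $\bar J$ be the compactified Jacobian of a rational curve whose only singularity is a plane branch with knot $K$.
\begin{enumerate}[\normalfont(i)]
\item The homotopy type of $\bar J$ depends only on $K$.
\item The lowest $a$-degree of the reduced Khovanov-Rozansky homology of $K$ is isomorphic, after regrading, to the associated graded of a filtration on $H^*(\bar J;\mathbb Q)$. In particular their dimensions agree.
\end{enumerate}
\end{corollarya}

The filtration in (ii) is the weight filtration of the slice. The conjecture of \cite{ORS} predicts that it matches the perverse filtration, and we do not prove this.

\section{Crossing Stokes directions}

In this section we prove the main Proposition. We rewrite the slice in terms of the unipotent groups which will later contain the Stokes matrices, as in Boalch's description of Stokes data \cite{Bo}.

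\subsection{From eigenvalues to braids}

\begin{notation}
Write $t=e^x$ with $x=u+i\theta$, and $\partial=d/dx$. Then $\lambda$ is a holomorphic $\ft$-valued function on a half-plane $u\ll0$, with $\lambda(x+2\pi i)=w\lambda(x)$. For each root we have
\[
\alpha(\lambda)=c_\alpha e^{\nu_\alpha x}(1+o(1))\quad\text{as }u\to-\infty,\qquad c_\alpha\neq0,\quad\nu_\alpha>0 .
\]
Set $Q(x):=\int_{-\infty}^x\lambda$ and $f_\alpha(\theta):=\re(c_\alpha e^{i\nu_\alpha\theta})$. A zero of some $f_\alpha$ is called a \emph{Stokes direction}. Real parts in $\ft$ are taken with respect to $\ft_{\mathbb R}:=X_*(T)\otimes\mathbb R$.
\end{notation}

Choose an increasing sequence $(\theta_k)_{k\in\mathbb Z}$ avoiding the Stokes directions, with $\theta_{k+r}=\theta_k+2\pi$ and with gaps smaller than every $\pi/\nu_\alpha$. The set $\fR_k:=\{\alpha:f_\alpha(\theta_k)<0\}$ is the positive system defined by $-\re\lambda(u+i\theta_k)$ for $u\ll0$, and $\fR_{k+r}=w\fR_k$. Let $N_k$ be its unipotent group, and let $\Sigma_k$ be the strip $\theta_{k-1}\le\theta\le\theta_k$.

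\begin{lem}\label{lem:mesh}
After refining the sequence and rescaling $t$ by a positive constant, $\lambda$ is holomorphic near the half-plane $u\le0$ and the following hold there.
\begin{enumerate}[\normalfont(i)]
\item Both $\re\alpha(\lambda)$ and $\re\alpha(Q)$ are negative for $\alpha\in\fR_k$ and $\theta$ in a fixed neighbourhood of $\theta_k$, and also for $\alpha\in\fR_{k-1}\cap\fR_k$ on $\Sigma_k$.
\item There are nonreal numbers $v_k$ such that no $\re(v_k\alpha(\lambda))$ vanishes anywhere on $\Sigma_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first the leading terms $c_\alpha e^{\nu_\alpha x}$. The inequalities for $\lambda$ in (i) hold for them, as consecutive zeros of $f_\alpha$ are $\pi/\nu_\alpha$ apart. For each $\theta$ a generic $v$ satisfies $\re(vc_\alpha e^{i\nu_\alpha\theta})\ne0$ for all $\alpha$. This persists near $\theta$, so by compactness (ii) holds for the leading terms once the gaps are small. Rescaling $t$ makes the error terms uniformly small. The claims for $Q$ follow by integrating along rays.
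\end{proof}

\begin{defn}\label{def:braid}
Conjugate $\lambda$ so that $\fR_0=\fR_+$. Write $\fR_k=y_k\fR_+$ with $y_k\in W$ and set $w_k:=y_k^{-1}y_{k+1}$. The \emph{braid of $\gamma$} is the product of reduced braids $\beta:=b_{w_0}\cdots b_{w_{r-1}}$. We write $\dot w$ for the corresponding product of Tits lifts, which has finite order.
\end{defn}

Refining the sequence does not change $\beta$. Moving $\theta_0$ changes it by cyclic shifts, and our results hold for every choice. If $w^n=1$, then over $n$ periods each $f_\alpha$ passes $n\nu_\alpha$ times from negative to positive. Hence every simple reflection occurs in $\beta$, and
\begin{equation}\label{eq:length}
\ell=\sum_{\alpha\in\fR}\nu_\alpha .
\end{equation}

\subsection{Cross sections and transversality}

\begin{defn}
Let $\cC$ be the variety of pairs $p=(\tau,(n_k)_{k\in\mathbb Z})$ with
\[
\tau\in\dot w(T^w)^\circ,\qquad n_k\in N_k,\qquad n_{k+r}=\tau n_k\tau^{-1},
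\]
and set $\mu(p):=n_0\cdots n_{r-1}\tau$. The group $\cG:=\prod_{k=0}^{r-1}(N_{k-1}\cap N_k)$ acts on $\cC$ by $n_k\mapsto a_kn_ka_{k+1}^{-1}$, where $a_{k+r}:=\tau a_k\tau^{-1}$. This conjugates $\mu$ by $a_0$.
\end{defn}

For a reduced word of $w_k$, the products of the factors $p_i(z)\dot s_i$ parametrise $(N_+\cap w_kN_-w_k^{-1})\dot w_k$. Moving all lifts to the right therefore identifies $S_\beta$, compatibly with $\mu$, with the subvariety of $\cC$ where each $n_k$ involves only roots in $\fR_k\backslash\fR_{k+1}$.

The next statement is a cross section of the type considered in \cite{HL,Ma}, for the group $G^r$ with a cyclic twist. We prove it with the filtration of \cite{NTY}; for its counterpart in Stokes theory see \cite{LR}.

\begin{lem}\label{lem:cross}
The action map $\cG\times S_\beta\to\cC$ is an isomorphism. The same holds if $\tau$ is allowed to range over $\dot wT$ on both sides.
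\end{lem}

\begin{proof}
For $\alpha\in\fR_k$ let $e_k(\alpha)$ be the least $j\ge1$ with $\alpha\notin\fR_{k+j}$. It is determined by the first zero of $f_\alpha$ after $\theta_k$. Suppose that $\alpha$, $\alpha'$ and $\alpha+\alpha'$ lie in $\fR_k$. If $\nu_\alpha<\nu_{\alpha'}$ then $f_{\alpha+\alpha'}=f_\alpha$. If $\nu_\alpha=\nu_{\alpha'}$ then $f_{\alpha+\alpha'}=f_\alpha+f_{\alpha'}$, whose first zero lies between those of its two summands. In either case $e_k(\alpha+\alpha')$ lies between $e_k(\alpha)$ and $e_k(\alpha')$. So the conditions $e_k\le j$ and $e_k=j$ define subgroups of $N_k$, and multiplication $N_k^{\le j-1}\times N_k^{j}\to N_k^{\le j}$ is an isomorphism of varieties.

Suppose that $j\ge2$ and that $n_k\in N_k^{\le j}$ for all $k$. Factorise $n_k=n_k'a_{k+1}$ accordingly. Then
\[
a_{k+1}\in N_k^j\subseteq N_k\cap N_{k+1}^{\le j-1},\qquad a_kn_ka_{k+1}^{-1}=a_kn_k'\in N_k^{\le j-1}.
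\]
By descending induction on $j$ we obtain a morphism $\cC\to\cG\times S_\beta$ which is a section of the action map, and hence a closed immersion. Both varieties are irreducible of the same dimension, so it is an isomorphism.
\end{proof}

\begin{lem}\label{lem:smooth}
The following morphism is smooth:
\[
\Pi:G^r\times\cC\longrightarrow G^r,\qquad(a,p)\longmapsto(a_0n_0a_1^{-1},\dots,a_{r-2}n_{r-2}a_{r-1}^{-1},a_{r-1}n_{r-1}\tau a_0^{-1}).
\]
\end{lem}

\begin{proof}
By equivariance we may take $a=1$. Using an invariant form, write a covector as a sequence $X_k\in\g$ with $X_{k+r}=\Ad(\tau)X_k$, where $X_k$ pairs with $n_k^{-1}\delta n_k$. Suppose that it annihilates the image of $d\Pi$. Varying $a$ gives $X_{k-1}=\Ad(n_k)X_k$, and varying $n_k$ gives $X_k\in\ft\oplus\mathfrak n_k$. Hence $X_{k-1}$ also lies in $\ft\oplus\mathfrak n_k$, and all $X_k$ have the same component in $\ft$. This component is fixed by $w$, and varying $\tau$ shows that it is orthogonal to $\ft^w$, so it is zero. Thus $(X_{k-1})_k$ lies in the Lie algebra of the stabiliser of $p$ in $\cG$, which is trivial by the previous lemma.
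\end{proof}

We deduce the main Proposition:

\begin{proof}
(i): The composition of $\Pi$ with multiplication is the smooth map $(a,p)\mapsto a_0\mu(p)a_0^{-1}$. By Lemma \ref{lem:cross} it factors through a surjection onto $G\times S_\beta$.

(ii): Let $\cC'$ be defined as $\cC$ but with $\tau\in\dot wT$. To $(y,p)\in G\times\cC'$ attach $g=y\mu(p)y^{-1}$ and the conjugates $B^{(k)}$ of $TN_k$ by $yn_0\cdots n_{k-1}$. Consecutive ones are in relative position $w_k$, and $B^{(k+r)}=gB^{(k)}g^{-1}$. Conversely, given such data choose $b_k$ carrying $(TN_{k-1},TN_k)$ to $(B^{(k-1)},B^{(k)})$ for $0\le k\le r$. Adjust them by elements of $T$ so that $n_k:=b_k^{-1}b_{k+1}$ lies in $N_k$, and adjust $b_r$ by $N_{r-1}\cap N_r$ so that $\tau:=b_r^{-1}gb_0$ lies in $\dot wT$. These choices form a torsor under $T\ltimes\cG$. Since $\dot wT=T\times^{\tilde T}\dot w(T^w)^\circ$, Lemma \ref{lem:cross} identifies the variety of such data with $G\times^{\tilde T}S_\beta$. A pair of Borel subgroups in position $w_k$ refines uniquely along a reduced word, so pulling back to $\tilde\cN$ gives the isomorphism.

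By (i) the variety $\cZ(\beta)$ has pure dimension. Stratify it by the relative positions $x_j\in W$ of the pairs $(B',B_j)$; note that $x_\ell=x_0$. Given $B'$, the choices of $B_0$ and (at the end) of $u$ together contribute $\dim N_+$ to the dimension. The choice of $B_j$ for $j\geq1$ contributes $0$ if $x_j<x_{j-1}$ and $1$ otherwise. A stratum of dimension $2\dim N_++\ell$ therefore has no descents, so all $x_j$ are equal. This forces $x_0s_{i_j}<x_0$ for every $j$, so $x_0$ is the longest element. That stratum is nonempty and irreducible, and all others have smaller dimension.
\end{proof}

\subsection{Polynomial bounds}

Our Stokes data will at first be defined only up to exponentially small errors. Transversality lets us remove them.

\begin{notation}\label{not:size}
Fix a maximal compact subgroup $G_c$ containing the $\dot s_i$ and the compact form $T_c$ of $T$. Embed $G$ in a special linear group so that $G_c$ is unitary. The \emph{size} of $p\in\cC$ is
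\[
\|p\|:=2+\|\tau\|+\sum_{k=0}^{r-1}\|\log n_k\| .
\]
This is a proper semialgebraic function, invariant under $\tilde T\cap T_c$. Every regular function on $\cC$ is bounded by a power of it.
\end{notation}

\begin{lem}\label{lem:poly}
There is a constant $C\geq1$ with the following properties.
\begin{enumerate}[\normalfont(i)]
\item If $p=a\cdot s$ with $a\in\cG$ and $s\in S_\beta$, then $\|s\|$ and the $\|\log a_k\|$ for $0\le k<r$ are at most $\|p\|^C$.
\item Let $\epsilon_0,\dots,\epsilon_{r-1}\in\g$ have norm at most $\epsilon\le\|p\|^{-C}$. Then there is a point $(a,p')$ with
\[
\Pi(a,p')=(n_0e^{\epsilon_0},\dots,n_{r-1}e^{\epsilon_{r-1}}\tau),
\]
such that $a_k-1$, $\tau'\tau^{-1}-1$ and $\|p'\|-\|p\|$ all have norm at most $\epsilon\|p\|^C$. It depends continuously and $(\tilde T\cap T_c)$-equivariantly on the data.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Lemma \ref{lem:cross}. For (ii), since $\Pi$ is a smooth morphism of affine varieties, $d\Pi$ has an algebraic right inverse, which we make equivariant by averaging. Use it to lift the path $(n_0e^{\sigma\epsilon_0},\dots,n_{r-1}e^{\sigma\epsilon_{r-1}}\tau)$ for $0\le\sigma\le1$, starting at $(1,p)$. Within distance $1$ of $(1,p)$ in a fixed affine embedding, the speed of the lift is at most $\epsilon$ times a fixed power of $\|p\|$. For $C$ large the lift thus exists up to $\sigma=1$ and satisfies the bounds.
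\end{proof}

\section{A local Hitchin system}\label{sec:hitchin}

The usual way to place $\Gr_\gamma$ inside a smooth space is Ng\^o's product formula for Hitchin fibres \cite{Ng}, which brings in a global abelian variety. We instead perform a reduction of the analytic Grassmannian of \cite{PS} by the negative loops in the centraliser of $\gamma$.

\subsection{A maximum principle}

\begin{notation}
Fix $0<\rho<1$, to be specified in \S\ref{sec:wkb}. Let $\cH$ be the Hilbert algebra of holomorphic functions on $\rho<|t|<1$ with boundary values of Sobolev class $H^1$, and let $\cH_+$ consist of those extending to the unit disc. Write $\dot w=\exp(2\pi i\eta)$ with $\eta$ semisimple, and set
\[
\cL:=e^{x\eta}G(\cH),\qquad\cL_+:=G(\cH_+),\qquad\fl:=\Ad(e^{x\eta})\g(\cH).
\]
Thus $\cL$ consists of loops with $g(x+2\pi i)=\dot wg(x)$. We decompose $\fl=\ft_-\oplus\ft^w\oplus\ft_+\oplus\fl^\perp$, where $\fl^\perp$ takes values in the sum of the root spaces, and $\ft_\pm$ consists of the $\ft$-valued series in positive or negative (fractional) powers of $t$.
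\end{notation}

The element $\Ad(e^{-x\eta})\lambda$ of $\g((t))$ is stably conjugate to $\gamma$. It is therefore conjugate to $\gamma$, because tori over $\C((t))$ have trivial $H^1$. So we may regard $\Gr_\gamma$ as the subset of the Hilbert manifold $\cL/\cL_+$ represented by those Laurent polynomial loops $g$ for which $g^{-1}\lambda g$ is holomorphic at $t=0$. The commuting groups
\begin{equation}\label{eq:theta}
\Theta:=\{e^{\chi x}d:\chi\in\ft^w_{\mathbb R},\ d\in T_c,\ w(d)=e^{2\pi i\chi}d\}\qquad\text{and}\qquad\exp(\ft_-)
\end{equation}
act on $\cL$ by left multiplication. The subgroup $d=1$ of $\Theta$ is $\Lambda$, and $\Theta/\Lambda=\tilde T\cap T_c$. On $\tilde S_\beta$, where $\tau=\dot we^{-2\pi i\kappa}$, the element $e^{\chi x}d$ acts by $\kappa\mapsto\kappa+\chi$ and $n_k\mapsto dn_kd^{-1}$. Set $\Gamma:=\Lambda\times\exp(\ft_-)$.

For $g\in G_ce^{X}G_c$ with $X\in\ft_{\mathbb R}$ put $\dist(g):=|X|$, for a $W$-invariant Euclidean norm. This is the supremum of $|\omega|^{-1}\log\|g\|_{\omega}$, where $\|g\|_\omega$ is the operator norm in the irreducible representation with highest weight $\omega\ne0$. Hence $\dist$ is subadditive, and both $\dist$ and $\dist^2$ are plurisubharmonic. For $\chi\in\ft^w_{\mathbb R}$ and $\xi=\sum_{\nu>0}\xi_\nu e^{-\nu x}$ in $\ft_-$, the mean of $|\re(\chi x+\xi)|^2$ over the circle $|t|=e^u$ is
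\begin{equation}\label{eq:mean}
|\chi|^2u^2+\frac12\sum_{\nu>0}|\xi_\nu|^2e^{-2\nu u}.
\end{equation}
This decreases in $u<0$, whereas the circular means of a subharmonic function on a disc increase. We will use this observation twice.

\begin{lem}\label{lem:max}
Let $\log\rho<u_1<u_2<0$. Let $g_j\to g$ and $g_j'\to g'$ in $\cL$, let $z_j\in\Gamma$, and let $H_j$ be holomorphic maps from the open unit disc to $G$. Suppose that
\[
g_jH_jg_j'^{-1}=F_jz_jF_j'
\]
on one period of $u_1\le u\le u_2$, where $F_j$ and $F'_j$ are arbitrary functions tending uniformly to $1$. Then along a subsequence $H_j$ converges near $t=0$ to some $H\in\cL_+$, and $gH=zg'$ for some $z\in\Gamma$. If $F_j=F_j'=1$, then moreover $z_j\to z$ in $\Gamma$.

In particular, $\Gamma$ acts freely and properly on $\cL/\cL_+$.
\end{lem}

\begin{proof}
Write $z_j=\exp(\chi_jx+\xi_j)$ and let $I_j(u)$ be the square root of \eqref{eq:mean}. The exponents $\nu$ are bounded away from zero, so $I_j(u_2)\le qI_j(u_1)$ for a constant $q<1$. On the annulus we have $\dist(H_j)=|\re(\chi_jx+\xi_j)|+O(1)$, and subharmonicity of $\dist(H_j)^2$ gives $I_j(u_1)\le I_j(u_2)+O(1)$. Hence $I_j(u_1)$ is bounded.

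So $\chi_j$ is bounded and $\xi_j$ is locally bounded on $u>u_1$. Then $\dist(H_j)$ is bounded on the circle $u=u_2$, and therefore inside it. By Montel's theorem we may assume that $\chi_j=\chi$, that $\xi_j\to\xi$ on $u>u_1$, and that $H_j\to H$ on $|t|<e^{u_2}$. In between we have $gH=zg'$ with $z=\exp(\chi x+\xi)$. This identity continues $z$ inwards to $|t|=\rho$ and $H$ outwards to $|t|=1$, with $H^1$ boundary values. Thus $z\in\Gamma$ and $H\in\cL_+$.

If $F_j=F'_j=1$ then $z_j=g_jH_jg_j'^{-1}$ converges in $H^1$ on the circle $|t|=\rho$, hence in $\Gamma$. This is properness. If $z$ fixes a point then its powers have a convergent subsequence, so $z=1$.
\end{proof}

\subsection{Reducing by negative loops}

\begin{defn}
Let $\hat M$ be the space of pairs
\[
(g\cL_+,\psi)\in\cL/\cL_+\times(\lambda+\ft_-+\ft^w)\qquad\text{such that}\qquad\phi:=g^{-1}\psi g\in\g(\cH_+),
\]
and set $M:=\hat M/\exp(\ft_-)$. For a test variety $Y$, define $M(Y)$ by adding a point of $Y$ over $\phi(0)$, modulo $\cL_+$. We use the same notation for subsets of $M$.
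\end{defn}

\begin{prop}\label{prop:M}
\begin{enumerate}[\normalfont(i)]
\item The map $g\mapsto(g,\lambda)$ is a continuous bijection from $\Gr_\gamma$ onto the locus $\psi=\lambda$ in $M$.
\item Near this locus $M$ is a Hausdorff complex manifold of dimension $\dim S_\beta$, over which $\hat M$ is a principal bundle and on which $\Lambda$ acts freely and properly. If $Y$ is smooth, then over this neighbourhood $M(Y)$ is a complex manifold of dimension $\dim S_\beta+\dim Y-\dim G$.
\end{enumerate}
\end{prop}

\begin{proof}
(i): Suppose that $\psi=\lambda$, and pass to a root $t^{1/n}$ in which $g$ and $\lambda$ are single-valued. The solutions $g_0$ of $\phi=g_0^{-1}\lambda g_0$ form a $T$-torsor on the punctured disc. By Hilbert 90 it has a meromorphic section near the origin. This extends the torsor to the disc, where it is trivial, so there is a solution $g_0$ on the whole punctured disc which is meromorphic at the origin. Expanding the logarithm of the $T$-valued function $gg_0^{-1}$ gives a series $\xi$ in negative powers such that $e^{-\xi}g$ is meromorphic on the disc. If $e^\xi$ is itself meromorphic at the origin then $\xi=0$. Hence $\xi$ is unique, so it satisfies $\xi(x+2\pi i)=w\xi(x)$ and lies in $\ft_-$. This proves both surjectivity and injectivity.

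(ii): Let $g$ represent a point of $\Gr_\gamma$ and set $\fp:=\Ad(g)\g(\cH_+)$. The invariant polynomials of an element of $\ft_-\cap\fp$ are holomorphic on $\mathbb P^1$ and vanish at infinity, so
\begin{equation}\label{eq:free}
\ft_-\cap\fp=0 .
\end{equation}
The projection of $t\fp$ to $\ft_+$ contains $t^n\ft_+$ for $n$ large. A functional on $\ft_+$ annihilating this projection is thus given by pairing with an element of $\ft_-$ and integrating over the circle. That element is orthogonal to $t\fp$, so it lies in $\fp$ and vanishes by \eqref{eq:free}. Therefore
\begin{equation}\label{eq:onto}
t\fp\longrightarrow\ft_+\quad\text{is surjective.}
\end{equation}
As $\ad\lambda$ is invertible on $\fl^\perp$, it follows that $[\lambda,\fl]+\ft_-+\ft^w+t\fp=\fl$. In other words, $(g,\psi)\mapsto g^{-1}\psi g$ is a submersion to $\g(\cH)/t\g(\cH_+)$ at our point. So $\hat M$ is a Hilbert manifold there, and $\phi(0)$ is a submersion to $\g$ from the frame bundle at $t=0$.

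The infinitesimal action of $\ft_-$ and the linearised equation form a complex
\[
\ft_-\longrightarrow\fl/\fp\oplus(\ft_-\oplus\ft^w)\longrightarrow\fl/\fp,\qquad\xi\mapsto(\xi,0),\qquad(A,\zeta)\mapsto[\lambda,A]+\zeta,
\]
which is exact at both ends. Its Euler characteristic does not change when $\fp$ is replaced by a commensurable subspace stable under $\ad\lambda$. We take $\ft^w\oplus\ft_+\oplus\mathfrak q$ with $\mathfrak q:=\fp\cap\fl^\perp$. The $\ft$-valued part of the complex then contributes $\dim\ft^w$, and the rest contributes $\dim\mathfrak q/[\lambda,\mathfrak q]$. The latter is the order of vanishing of $\prod_\alpha\alpha(\lambda)$ at $t=0$, which is $\ell$ by \eqref{eq:length}. Hence the orbits of $\exp(\ft_-)$ have codimension $\dim S_\beta$ in $\hat M$.

By Lemma \ref{lem:max} the quotient by $\Gamma$ is Hausdorff, and a small transversal to an orbit meets each $\Gamma$-orbit at most once. These transversals provide charts and local trivialisations. The claim on $M(Y)$ follows because $\phi(0)$ is a submersion.
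\end{proof}

From now on we replace $M$ by a small $\Theta$-invariant neighbourhood of $\Gr_\gamma$. The sections of $\hat M\to M$ form an affine space. Using a partition of unity on $M/\Lambda$ and averaging over the compact group $\Theta/\Lambda$, we fix a continuous $\Theta$-equivariant section. Thus each $m\in M$ has a representative $(g\cL_+,\psi)$, where locally $g$ can be chosen continuously.

\subsection{From Higgs fields to connections}

\begin{lem}\label{lem:conn}
One can attach continuously to each $m\in M$ a twisted loop $A$ in $\g$, holomorphic on $\rho<|t|<1$ with $L^2$ boundary values, such that
\begin{enumerate}[\normalfont(i)]
\item $A':=g^{-1}Ag-g^{-1}\partial g$ is holomorphic on the disc and vanishes at $t=0$,
\item the $\ft$-component $A_\ft$ of $A$ involves no positive powers of $t$, and
\item the point $zm$ for $z\in\Theta$ has the loop $zAz^{-1}+(\partial z)z^{-1}$.
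\end{enumerate}
\end{lem}

\begin{proof}
Conditions (i) and (ii) are affine in $A$, depend only on the coset $g\cL_+$, and are preserved by the action in (iii). So it suffices to satisfy them locally. We may take $g=e^\xi g_0e^{X}$, with $\xi\in\ft_-$, with $g_0$ a fixed Laurent polynomial loop, and with $X$ involving only negative powers. Then $g$ is holomorphic on $|t|>\rho$, so the positive part of $(\partial g)g^{-1}$ has $H^1$ boundary values. Surjectivity in \eqref{eq:onto} is an open condition. We can therefore continuously choose $A'\in t\g(\cH_+)$ such that $A:=(\partial g)g^{-1}+gA'g^{-1}$ satisfies (ii).
\end{proof}

For $\hbar>0$ we will study the $G$-valued solutions $V$ of the first of the equivalent equations
\begin{equation}\label{eq:ode}
\partial V=(\psi/\hbar+A)V,\qquad\partial Z=(\phi/\hbar+A')Z,\qquad Z=g^{-1}V .
\end{equation}
The second is defined on the entire half-plane $u<0$, and has a regular singularity at $t=0$ with residue $\phi(0)/\hbar$.

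\section{From connections to slices}

In this section we construct the maps $\Psi_\hbar$ and prove the main Lemma. The first step is a classical WKB argument \cite{Wa}. The idea that the exponential growth of Stokes data measures the position in the Hitchin base is taken from \cite{GMN,KNPS}. Those papers work with the spectral network of a smooth spectral curve. Our curves are arbitrarily singular, so we stay on an annulus away from all turning points and control its interior by subharmonicity.

\subsection{Stokes data}\label{sec:wkb}

We choose constants in the following order, using Lemma \ref{lem:mesh}(i) and the constant $C$ of Lemma \ref{lem:poly}.
\begin{enumerate}[(a)]
\item Choose $u_+<0$ such that every rectangle $[u_-,u_+]\times[\theta_{k-1},\theta_k]$ is contained in a closed parallelogram $\Omega_k\subset\Sigma_k\cap\{u<0\}$ with sides parallel to $1$ and $v_k$.
\item Choose $c>0$ such that $\re\alpha(Q)<-3c$ at $u_++i\theta_k$ for $\alpha\in\fR_k$.
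\item Choose $u_1<u_2<u_+$ such that $|\alpha(Q)|<c$ on $\cA:=\{u_1\le u\le u_2\}$ for all roots.
\item Choose $0<c'<c$ such that $\re\alpha(Q)<-c'$ on $\cA\cap\Sigma_k$ for $\alpha\in\fR_{k-1}\cap\fR_k$.
\item Choose $\delta>0$ with $C\delta<c'$, and $u_-<u_1$ such that $|\alpha(Q)|<\delta$ at $u=u_-$ for all roots.
\item Fix the parallelograms for this $u_-$, and choose $\rho$ so that they lie in $u>\log\rho$.
\end{enumerate}

\begin{prop}\label{prop:wkb}
There are $\hbar_0>0$ and a closed $\Theta$-invariant neighbourhood $U$ of $\Gr_\gamma$ in $M$, compact modulo $\Lambda$, with the following property. To $m\in U$ and $0<\hbar\le\hbar_0$ one can attach, continuously and $\Theta$-equivariantly, a point $\Psi_\hbar(m)=(\kappa,(n_k))$ of $\tilde S_\beta$ and solutions $V_k$ of \eqref{eq:ode} such that
\begin{equation}\label{eq:stokes}
V_{k+1}=V_kn_k,\qquad V_{k+r}(x+2\pi i)=\dot wV_k(x)\tau^{-1},
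\end{equation}
and such that for $0\le k<r$ we have on $\cA\cap\Sigma_k$
\begin{equation}\label{eq:asymp}
V_k=(1+O(\hbar))E,\qquad E=\exp(Q/\hbar+\kappa x+\xi),\qquad\hbar(\kappa+\partial\xi)=\psi-\lambda+O(\hbar),
\end{equation}
with $\xi\in\ft_-$. The estimates are uniform on compact subsets of $U$.
\end{prop}

Here $z=e^{\chi x}d$ acts on solutions by $V_k\mapsto zV_kd^{-1}$.

\begin{proof}
We work on a compact subset of $U$ whose interior meets every $\Lambda$-orbit. By Lemma \ref{lem:conn}(ii) we may define $\kappa\in\ft^w$ and $\xi\in\ft_-$ by $\psi/\hbar+A_\ft=\lambda/\hbar+\kappa+\partial\xi$. With $\tau=\dot we^{-2\pi i\kappa}$ we then have $E(x+2\pi i)=\dot wE(x)\tau^{-1}$. Shrink $U$ and $\hbar_0$ so that the inequalities for $\lambda$ in Lemma \ref{lem:mesh} hold for $\psi$ on the parallelograms, so that the strict inequalities in (b)--(e) hold uniformly over one period with $\hbar\log E$ in place of $Q$, and so that $\|\tau\|\le e^{\delta/2\hbar}$. Below we will change $\kappa$ by $O(\hbar)$, which does not affect \eqref{eq:asymp}.

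\emph{Step 1: solutions on parallelograms.} Fix $0\le k<r$ and a root $\alpha$. The function $\re\int\alpha(\psi)\,dx$ is strictly monotone along both horizontal sides of $\Omega_k$, and along all segments parallel to $v_k$. So there is a corner $x_\alpha$ from which every point of $\Omega_k$ is reached, first horizontally and then parallel to $v_k$, along a path on which this function decreases at a rate bounded away from zero. Consider continuous functions $\varphi$ on $\Omega_k$, holomorphic inside, with values in the sum of the root spaces. On them, the operator
\[
(I\varphi)_\alpha(x):=\int_{x_\alpha}^x\exp\Bigl(\frac1\hbar\int_{x'}^x\alpha(\psi)\Bigr)\varphi_\alpha(x')\,dx'
\]
has norm $O(\hbar)$, and is a right inverse of $\partial-\hbar^{-1}\ad\psi$. For $f=I\varphi$, the substitution $V=e^fV'$ replaces $A$ in \eqref{eq:ode} by
\[
\Ad(e^{-f})A-\frac{1-e^{-\ad f}}{\ad f}\,\varphi=A-\varphi+R(\varphi),
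\]
where on any fixed ball $R$ and its Lipschitz constant are $O(\hbar)$. By the contraction principle there is a unique $\varphi$ in a large ball for which this expression is $\ft$-valued, and it then equals $A_\ft+O(\hbar)$. Integrating the error from a fixed point of $\Omega_k$ gives a solution $V_k=(1+O(\hbar))E$ on $\Omega_k$. Define $V_k$ for the other values of $k$ by the second equation of \eqref{eq:stokes}.

\emph{Step 2: approximate Stokes matrices.} Write $V_{k+1}=V_kq_k$ with $q_k\in G$ constant. On the segment $[u_-,u_+]+i\theta_k$ we have $Eq_kE^{-1}=1+O(\hbar)$. Hence $q_k=n_kh_k\bar n_k$, with $n_k\in N_k$, $h_k\in T$ and $\bar n_k$ in the opposite unipotent group, and the conjugate of each factor by $E$ is $1+O(\hbar)$. Evaluating at $u_-$ and at $u_+$ gives
\[
\|\log n_k\|=O(\hbar e^{\delta/\hbar}),\qquad h_k=1+O(\hbar),\qquad\|\log\bar n_k\|=O(\hbar e^{-3c/\hbar}).
\]
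Replace $V_k$ by $V_kd_k$, where $d_k\in T$ and $d_{k+1}=h_k^{-1}d_k$. This removes the $h_k$ and multiplies $\tau$ by $h_0\cdots h_{r-1}d_0^{-1}w(d_0)$. Since $\ft=\ft^w\oplus(1-w)\ft$, there is a unique $\log d_0=O(\hbar)$ in $(1-w)\ft$ for which the logarithm of this factor lies in $\ft^w$. We absorb it into $\kappa$. Now $p=(\tau,(n_k))$ is a point of $\cC$ of size at most $e^{\delta/\hbar}$, and $q_k=n_k\bar n_k$.

\emph{Step 3: exact Stokes matrices.} Apply Lemma \ref{lem:poly}(ii) with $\epsilon_k=\log\bar n_k$, and replace $V_k$ by $V_ka_k$ for $0\le k<r$. After an exponentially small change of $\kappa$, the relations \eqref{eq:stokes} hold exactly for the resulting point $p'\in\cC$. We have $a_k=1+O(e^{-2c/\hbar})$, so by (c) the conjugate $Ea_kE^{-1}$ is $1+O(\hbar)$ on $\cA\cap\Sigma_k$.

\emph{Step 4: moving into the slice.} Write $p'=a\cdot s$ with $a\in\cG$ and $s\in S_\beta$, and again replace $V_k$ by $V_ka_k$. Then \eqref{eq:stokes} holds for $s$. By Lemma \ref{lem:poly}(i) we have $\|\log a_k\|=O(e^{C\delta/\hbar})$. As $a_k$ lies in $N_{k-1}\cap N_k$, it follows from (d) and (e) that $Ea_kE^{-1}=1+O(\hbar)$ on $\cA\cap\Sigma_k$. This proves \eqref{eq:asymp}.

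Each step is continuous in $(m,\hbar)$. Under $z\in\Theta$, the function $\Ad(z)f$ solves the problem of Step 1 for $zm$ with the same conditions $f_\alpha(x_\alpha)=0$. By uniqueness Step 1 is equivariant, and the other steps are equivariant by construction. So the construction extends from our compact subset to $U$.
\end{proof}

Suppose now that $\phi(0)$ is nilpotent. By \eqref{eq:stokes} the solution $Z_0:=g^{-1}V_0$ satisfies $Z_0(x+2\pi i)=Z_0(x)\mu^{-1}$. A nilpotent residue is nonresonant, so
\begin{equation}\label{eq:residue}
Z_0=P(t)e^{xX},\qquad\mu=\exp(-2\pi iX),\qquad\phi(0)=\hbar\,P(0)XP(0)^{-1},
\end{equation}
where $X\in\cN$ and $P$ is a holomorphic map from the disc to $G$. Both depend continuously on the data.

\begin{defn}\label{def:psi}
For a test variety $Y$ we define $\Psi_\hbar:U(Y)\to\tilde S_\beta(Y)$ by
\[
(g,\psi,y)\longmapsto\bigl(\Psi_\hbar(m),\ \hbar^{-1}\cdot P(0)^{-1}y\bigr).
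\]
\end{defn}

This does not depend on the representative $g$. It is $\Theta$-equivariant and natural in $Y$, and it identifies $U(Y)$ with the pullback of $\tilde S_\beta(Y)$ along $U(\cN)\to\tilde S_\beta(\cN)$.

\subsection{Growth of Stokes data}

We now prove the main Lemma. Choose representatives $g_j\to g$ of the points $m_j\to m$. We drop the index $j$ from $\hbar$, $\kappa$, $\xi$, $n_k$ and $V_k$, and write $Z_k:=g_j^{-1}V_k$. A sequence in $G$ will be called \emph{subexponential} if $\hbar\,\dist(\cdot)\to0$. Write $\psi-\lambda=\kappa_\infty+\partial\xi_\infty$ for the limit point $m$, so that $\hbar\kappa\to\kappa_\infty$ and $\hbar\xi\to\xi_\infty$. By Proposition \ref{prop:M}(i), $m$ lies in $\Gr_\gamma(Y)$ if and only if both limits vanish.

We begin with the implication $\Rightarrow$ of part (i):

\begin{proof}
By assumption $\tau$ and the $n_k$ are subexponential, so $\kappa_\infty$ is real. On a slightly widened strip $\Sigma_k\cap\{u<0\}$ consider the subharmonic function
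\[
\sigma_k:=\hbar\,\dist(Z_ke^{-Q/\hbar}).
\]
Near the ray $\theta=\theta_k$ the element $e^{Q/\hbar}n_ke^{-Q/\hbar}$ is subexponential by Lemma \ref{lem:mesh}(i), so $\sigma_{k+1}-\sigma_k\to0$ there. By \eqref{eq:stokes} we also have $\sigma_{k+r}(x+2\pi i)-\sigma_k(x)\to0$. Equation \eqref{eq:ode} bounds the local Lipschitz constant of $\sigma_k$ by a fixed multiple of $\|\phi_j\|+\hbar\|A'\|+\|\lambda\|$, and \eqref{eq:asymp} determines its limit on $\cA$. Along a subsequence the $\sigma_k$ therefore converge to a single continuous subharmonic function $\sigma\ge0$ on the punctured disc, with
\[
\sigma=|\re(\kappa_\infty x+\xi_\infty)|\quad\text{on }\cA .
\]

Multiplying all $Z_k$ on the left by a fixed element of $G$ does not change $\sigma$, and it conjugates $\phi$. As $\phi(0)$ is nilpotent, we can make $\|\phi(0)\|$ arbitrarily small in this way. The Lipschitz bound then shows that $\sigma=o(|u|)$ as $u\to-\infty$. Hence $\sigma$ extends subharmonically across $t=0$, and the circular means of $\sigma^2$ are nondecreasing. By \eqref{eq:mean} this forces $\kappa_\infty=0$ and $\xi_\infty=0$.
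\end{proof}

Next we prove the implication $\Leftarrow$:

\begin{proof}
Now $\kappa_\infty=\xi_\infty=0$, so $\tau$ is subexponential and $\hbar\log E\to Q$. Write $g=e^{\xi_0}g_0$ with $\xi_0\in\ft_-$ and $g_0$ meromorphic on the disc. The functions $\mathsf V_k:=g_0Z_k$ satisfy
\begin{equation}\label{eq:limit-ode}
\hbar\,\partial\mathsf V_k=(\lambda+o(1))\mathsf V_k,
\end{equation}
locally uniformly on the entire half-plane $u<0$. At the point $u_1+i\theta_k$ we have $\mathsf V_k=(1+o(1))e^{-\xi_0}E$.

Fix $u<u_1$. Let $v$ be a unit vector of weight $\omega$ fixed by $N_k$ in an irreducible representation. On the segment $[u,u_1]+i\theta_k$, every other weight $\omega'$ satisfies $\re\omega'(\lambda)>\re\omega(\lambda)$. So any fixed thin cone around $\C v$ is preserved by \eqref{eq:limit-ode} in the direction of decreasing $u$, once $j$ is large. The vector $\mathsf V_kv$ starts in this cone at $u_1$. Integrating its growth rate gives
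\[
\hbar\log\|\mathsf V_k(u+i\theta_k)v\|\longrightarrow\re\omega(Q(u+i\theta_k)).
\]
Thus in the Iwasawa decomposition $\mathsf V_k(u+i\theta_k)\in G_ce^{X}N_k$ we have $\hbar X\to\re Q(u+i\theta_k)$.

Let $\epsilon>0$. Both $Q$ and $\lambda$ tend to zero as $u\to-\infty$, and \eqref{eq:limit-ode} bounds parallel transport around the circle $|t|=e^u$ in terms of $\lambda$. So we can fix $x_0=u\ll0$ such that for large $j$ the following elements satisfy $\hbar\,\dist\le\epsilon$:
\begin{itemize}
\item some representative of each coset $D_k:=\mathsf V_k(x_0)N_k=\mathsf V_{k+1}(x_0)N_k$, for $-1\le k<r$;
\item the monodromy $\mu':=\mathsf V_0(x_0)\,\mu\,\mathsf V_0(x_0)^{-1}$.
\end{itemize}
The set $N_{k-1}N_k$ is closed in $G$, and its elements can be factorised by regular functions. Hence for $0\le k<r$ the nonempty set $D_{k-1}\cap D_k$ contains an element $b_k$ with $\hbar\,\dist(b_k)=O(\epsilon)$. Put $b_{k+r}:=\mu'b_k\tau^{-1}$. Since $b_k\in\mathsf V_k(x_0)(N_{k-1}\cap N_k)$, the point $(\tau,(b_k^{-1}b_{k+1}))$ of $\cC$ lies in the $\cG$-orbit of $(\tau,(n_k))$. Its size is $e^{O(\epsilon)/\hbar}$, with an implied constant independent of $\epsilon$. Lemma \ref{lem:poly}(i) now yields the claim.
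\end{proof}

Finally we prove part (ii):

\begin{proof}
We use primes for the data of $m'_j$. The two points have the same $n_k$ and $\tau$. So they have the same $X$ in \eqref{eq:residue}, and $\kappa-\kappa'$ lies in $\Lambda$. Hence
\[
H_j:=Z_kZ_k'^{-1}=PP'^{-1}
\]
is independent of $k$ and holomorphic on the disc, and $z_j:=EE'^{-1}$ lies in $\Gamma$. By \eqref{eq:asymp} we have $g_jH_jg_j'^{-1}=(1+o(1))z_j(1+o(1))$ on $\cA$. Lemma \ref{lem:max} provides $H\in\cL_+$ and $z\in\Gamma$ with $gH=zg'$, and its proof shows that $\kappa-\kappa'$ and $\xi-\xi'$ stay locally bounded. Thus $\psi=\psi'$ in the limit. By Definition \ref{def:psi} the points of $Y$ satisfy $y_j=H_j(0)y_j'$, so $y=H(0)y'$. Altogether $m$ lies in $\Lambda m'$.
\end{proof}

\section{Counting degrees}

In this section we prove the main Theorem and its corollaries. We follow Eilenberg's observation \cite{Ei} that a map with small fibres has an approximate left inverse. Between manifolds of equal dimension this forces degree $\pm1$, which spares us from solving the inverse monodromy problem.

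\subsection{Smooth test varieties}

\begin{prop}\label{prop:degree}
If $Y$ is smooth, then $\bar\Psi_\hbar:\Gr_\gamma(Y)/\Lambda\to S_\beta(Y)$ is a homotopy equivalence for all sufficiently small $\hbar$.
\end{prop}

\begin{proof}
We may assume that $Y$ is connected. Write
\[
\mathsf X:=\Gr_\gamma(Y)/\Lambda,\qquad\mathsf S:=S_\beta(Y),\qquad f:=\bar\Psi_\hbar:U(Y)/\Lambda\longrightarrow\mathsf S .
\]
By Proposition \ref{prop:M} and part (i) of the main Proposition, a neighbourhood of $\mathsf X$ in the domain and the space $\mathsf S$ are complex manifolds of the same real dimension $n$. The compact analytic space $\mathsf X$ is a Euclidean neighbourhood retract. Choose an open neighbourhood $U_0$ with a retraction $\varrho:U_0\to\mathsf X$, and a smaller neighbourhood $U_1$ with compact closure in $U_0$.

For $\delta_i>0$ put $\mathsf S_i:=\{s\in\mathsf S:\|s\|<e^{\delta_i/\hbar}\}$ and $\mathsf W_i:=f^{-1}(\mathsf S_i)$. Using both implications in part (i) of the main Lemma and the compactness of $U(Y)/\Lambda$, we successively choose $\delta_1$, neighbourhoods $U_2\supseteq U_3$ of $\mathsf X$, and $\delta_2<\delta_1$, all independent of $\hbar$, such that for small $\hbar$
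\[
\mathsf X\subseteq\mathsf W_2\subseteq U_3\subseteq U_2\subseteq\mathsf W_1\subseteq U_1,
\]
and such that the inclusion $U_3\to U_2$ is homotopic to $\varrho$. Any sufficiently small $\delta_1$ will do. The maps $f:\mathsf W_i\to\mathsf S_i$ are then proper, and $\mathsf W_2\to\mathsf W_1$ factors through $\mathsf X$ up to homotopy. By semialgebraic triviality at infinity, the inclusions $\mathsf S_2\subseteq\mathsf S_1\subseteq\mathsf S$ are homotopy equivalences for small $\hbar$.

\emph{Step 1: degree.} Fix a Riemannian metric, and $\epsilon>0$ such that the closed $\epsilon$-balls around points of $\mathsf X$ are compact and lie in $U_2$. By part (ii) of the main Lemma, the diameters of the fibres of $f$ tend uniformly to zero with $\hbar$. By properness, $f(\mathsf W_1)$ is thus covered by open sets whose preimages are small. Embed $U_0$ in a Euclidean space, average chosen points of these preimages with a partition of unity, and retract to $U_0$. For small $\hbar$ this gives a map $e:f(\mathsf W_1)\to U_0$ such that $ef$ is homotopic to the inclusion, by a homotopy moving points less than $\epsilon$.

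Let $\mathsf W$ be a component of $\mathsf W_1$ containing a point $m$ of $\mathsf X$. The set $e^{-1}(m)\cap f(\mathsf W)$ is compact, as it lies in the image of the closed $\epsilon$-ball around $m$. So the orientation class at $m$ pulls back to a class in $H^n_c(f(\mathsf W);\mathbb Z)$. By the homotopy, its further pullback generates $H^n_c(\mathsf W;\mathbb Z)$. A proper closed subset of a connected $n$-manifold has vanishing $H_c^n$. Hence $f$ maps $\mathsf W$ onto a component of $\mathsf S_1$, with degree $\pm1$.

\emph{Step 2: surjectivity.} Take first $Y=\tilde\cN$. Then $\mathsf X$ is nonempty, so $f(\mathsf W_1)$ contains a component of $\mathsf S_1$. This image is stable under $\Theta/\Lambda$, which permutes the components transitively by part (ii) of the main Proposition. Thus $f(\mathsf W_1)=\mathsf S_1$. Since $\tilde\cN\to\cN$ is surjective, there is a $\delta_0>0$ such that for small $\hbar$ the image of $U(\cN)$ contains all points of $S_\beta(\cN)$ of size less than $e^{\delta_0/\hbar}$. For general $Y$ the map $f$ is obtained by base change, so taking $\delta_1\le\delta_0$ ensures that $f(\mathsf W_i)=\mathsf S_i$.

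\emph{Step 3: conclusion.} Now $\varrho e$ is a left homotopy inverse of $f:\mathsf X\to\mathsf S_1$. Every component of $\mathsf S_1$ meets $\mathsf S_2=f(\mathsf W_2)$, and hence meets $f(\mathsf X)$. So $f$ is bijective on components, and we restrict attention to one of them. Then $\mathsf W_2$ lies in the component $\mathsf W$ containing $\mathsf X$, so the proper map $\mathsf W_2\to\mathsf S_2$ has total degree $\pm1$.

A proper map of degree $\pm1$ lifts to no nontrivial connected covering of its target. By Poincar\'e duality it is also surjective on homology with arbitrary local coefficients. As $\mathsf W_2\to\mathsf S_1$ factors through $\mathsf X$ up to homotopy, the map $\mathsf X\to\mathsf S_1$ is surjective on $\pi_1$ and on homology with local coefficients. The left inverse shows that it is injective on $\pi_1$. Every local system on $\mathsf S_1$ is therefore pulled back along $\varrho e$, so the left inverse also gives injectivity on homology. We conclude by Whitehead's theorem.
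\end{proof}

\subsection{Arbitrary test varieties}

We can now prove the main Theorem:

\begin{proof}
Let $\Psi$ be the restriction of $\Psi_{\hbar_0}$. Part (i) was noted after Definition \ref{def:psi}.

(ii): It suffices to consider the quotients by $\Lambda$, since the covering $\Gr_\gamma(Y)$ is pulled back from the covering $\tilde S_\beta(Y)$. The maps $\Psi_\hbar$ are homotopic to each other, so the previous proposition settles the smooth case. In general we induct on $\dim Y$. Take an equivariant projective resolution $Y'\to Y$ which is an isomorphism away from the singular locus $Y_0$, and let $Y_0'$ be the preimage of $Y_0$. The claim holds for $Y'$, $Y_0$ and $Y_0'$. The space $S_\beta(Y)$ is the pushout of
\[
S_\beta(Y_0)\longleftarrow S_\beta(Y_0')\hookrightarrow S_\beta(Y'),
\]
because $S_\beta(Y')\to S_\beta(Y)$ is proper and surjective. It is a homotopy pushout, as the inclusion of a closed analytic subspace is a cofibration. The same holds for $\Gr_\gamma(Y)/\Lambda$, and $\Psi$ is natural, so the claim follows for $Y$.

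(iii): By (ii) we have $[\Fl_\gamma/\Theta]\simeq[S_\beta(\tilde\cN)/(\tilde T\cap T_c)]$. The right-hand side is equivalent to $[\cZ(\beta)/G]$ by part (ii) of the main Proposition. By (i), the map $\Psi$ identifies the pullbacks of the Springer sheaf on $[\cN/(G\times\C^\times)]$, and these define the two actions of $W$.
\end{proof}

We deduce Corollary \ref{cor:A}:

\begin{proof}
(i): The series $\lambda$ with given $w$ and given valuations $\nu_\alpha$ form the complement of finitely many hyperplanes in a complex vector space. Any two are therefore joined by a path in a complex line. Along this path the sets $\fR_k$ attached to a given sequence $(\theta_k)$ are locally constant, and hence so is the homotopy type of $\tilde S_\beta(Y)$.

(ii): By \eqref{eq:residue}, the map $\Psi$ sends a point with reduction type $\mathcal O$ to a point where $\mu$ lies in the corresponding unipotent class. Conversely, if that class meets $\mu(S_\beta)$ then $\Gr_\gamma(\bar{\mathcal O})$ is nonempty by the main Theorem, and it remains to see that some point has reduction type exactly $\mathcal O$. We use that the set of reduction types is closed upwards in the closure order \cite{Yu}: if an orbit in $\bar{\mathcal O}$ is a reduction type of $\gamma$, then so is $\mathcal O$.

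(iii): Let $w$ be elliptic and take $\lambda=\sum_{0<\nu<1}\lambda_\nu t^\nu$, with $\lambda_\nu$ generic in the $e^{2\pi i\nu}$-eigenspace of $w$. Then $\nu_\alpha$ is the least $\nu$ such that $\alpha$ is nonzero on this eigenspace. By He-Nie's length formula \cite{HN} (see also \cite[\S3]{NTY}), the sum of these numbers is the minimal length in the class of $w$. So by \eqref{eq:length}, $\beta$ is the reduced braid of an element of minimal length, which we rename $w$. By part (ii) of the main Proposition, a unipotent class meets $BwB$ if and only if it meets $S_\beta$. Now apply the main Theorem and (ii).
\end{proof}

And finally Corollary \ref{cor:B}:

\begin{proof}
Let $t$ be a transverse coordinate on the branch, of degree $n$, and let $\gamma\in\mathfrak{sl}_n[[t]]$ be multiplication by a second coordinate of trace zero. Then $\Gr_\gamma$ is homeomorphic to $\bar J$ \cite{La}, and the closure of $\beta$ is $K$. The valuations $\nu_\alpha$ are determined by the characteristic exponents of the branch, and hence by $K$. So (i) follows from Corollary \ref{cor:A}(i).

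Trinh \cite{Tr} proves that the lowest $a$-degree of the reduced Khovanov-Rozansky homology of the closure of $\beta$ is, after regrading, the weight-graded space of $W$-invariants in the $G$-equivariant Borel-Moore homology of $\cZ(\beta)$. Here $[\cZ(\beta)/G]$ is smooth with finite stabilisers, so this homology is dual to cohomology with compact supports and may be identified with ordinary cohomology. The group $\Theta$ is the centre of $\mathrm{SL}_n$, which acts trivially on $\Fl_\gamma$. By part (iii) of the main Theorem the invariants are therefore
\[
H^*(\Fl_\gamma;\mathbb Q)^W=H^*(\Gr_\gamma;\mathbb Q)=H^*(\bar J;\mathbb Q).\qedhere
\]
\end{proof}

\end{document}
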